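\documentclass[11pt]{article}
\usepackage[a4paper, top=2.5cm, bottom=2.5cm, left=2.2cm, right=2.2cm]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem,tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\prob}{\mathbf{P}}
\newcommand{\expect}{\mathbf{E}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\ratio}{\mathsf{CR}}
\newcommand{\sold}{\mathsf{sold}}
\newcommand{\free}{\mathsf{free}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\classqm}{\mathcal{Q}(q,[m])}

\title{Posted Prices for Subadditive and $q$-Partitioning Valuations:\\ Nearly Tight Triple-Logarithmic Bounds}
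\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $q$-partitioning valuations of Bangachev and Weinberg form a chain of classes over $m$ items, running from subadditive ($q=2$) to fractionally subadditive ($q=m$). We determine, up to a lower-order factor, the welfare that static anonymous item prices can guarantee at every level of this chain. Let $\gamma_q=\log_2\frac{q}{q-1}$, so that $\gamma_2=1$ and $\gamma_q=\Theta(1/q)$. Our two main results are:
\begin{enumerate}
\item[i)] An $\Omega\big((\log\log\log m)^{-\gamma_q}\big)$-competitive posted price mechanism for $q$-partitioning valuations. The best previous ratios were $\Omega\big(\frac{\log\log q}{\log\log m}\big)$ in general~\cite{BW23} and $\Omega\big(\frac{1}{\log\log m}\big)$ for subadditive valuations~\cite{DKL20}.
\item[ii)] A two-buyer instance on which no item prices are better than $O\big((\frac{\log\log\log\log m}{\log\log\log m})^{\gamma_q}\big)$-competitive. The case $q=2$ answers in the negative the open question of whether such prices give a constant ratio for subadditive buyers.
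\end{enumerate}
Consequently, a constant ratio is achievable if and only if $q=\Omega(\log\log\log\log m)$. Along the way, we show that the largest distance from a $q$-partitioning valuation to the fractionally subadditive class is $\Theta((\log m)^{\gamma_q})$.
\end{abstract}

\section{Introduction}
\subsection{Motivation}

A seller has $m$ items and faces buyers whose valuations are drawn independently from known distributions. In a \emph{posted price mechanism}, she puts one price on each item and never changes it. The buyers then arrive one by one, and each takes a favorite bundle among the unsold items. How much of the optimal expected welfare can such a mechanism guarantee?

For fractionally subadditive (XOS) valuations the answer is one half~\cite{FGL15}. For subadditive valuations, the best known guarantee is the $\Omega(1/\log\log m)$ of D\"utting, Kesselheim, and Lucier~\cite{DKL20}. Correa and Cristi~\cite{CC23} later obtained a constant with an online allocation rule that is not an item pricing. Whether item prices can also achieve a constant has remained open~\cite{CC23,MNP26,KMRS26}.

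Bangachev and Weinberg~\cite{BW23} connected the two classes by the chain of \emph{$q$-partitioning} valuations. These satisfy the inequalities of fractional subadditivity whenever the items are grouped into at most $q$ blocks. Their first main theorem is an $\Omega(\frac{\log\log q}{\log\log m})$-competitive posted price mechanism for this class. It recovers the known bounds at the two ends of the chain, and it is constant once $\log q\ge(\log m)^{\Omega(1)}$.

In this paper, we improve that theorem, including at its subadditive endpoint, and prove that little further improvement is possible. Logarithms are in base $2$, and throughout
$$\gamma_q:=\log\frac{q}{q-1}\in\Big[\frac1q,\ \min\Big\{1,\frac3q\Big\}\Big].$$

\subsection{Results Part I: The distance between partitioning classes}

We first ask what the $q$-partitioning property implies about fractional covers with more than $q$ blocks. Two statements give the answer up to an absolute constant.
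\begin{itemize}
\item \textbf{Few blocks control many blocks:} A $q$-partitioning valuation satisfies every fractional cover inequality on $N$ blocks up to a factor $O((\log N)^{\gamma_q})$ (Theorem~\ref{thm:closeness}). In particular, it is within a constant of XOS as soon as $q=\Omega(\log\log m)$.
\item \textbf{A source of hard valuations:} If $g$ is subadditive, then $g^{\gamma_q}$ is $q$-partitioning (Proposition~\ref{prop:power}). This transports hard subadditive examples to every level of the chain, and shows that the factor above is tight.
\end{itemize}
Both the distance between classes and the construction of hard $q$-partitioning valuations are listed as open directions in~\cite{BW23}.

\subsection{Results Part II: Posted price mechanisms}

\noindent\textbf{Main Result I:} For $q$-partitioning buyers, there are item prices that are $\Omega((\log\log\log m)^{-\gamma_q})$-competitive (Theorem~\ref{thm:positive}). For subadditive buyers, the ratio is $\Omega(1/\log\log\log m)$.

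\medskip
The analyses in~\cite{DKL20,BW23} scan a doubly exponential sequence of about $\log\log m$ selling probabilities, using the same probability for all items at each step. We instead let every item run its own binary search over this sequence, which takes $O(\log\log\log m)$ rounds. The difficulty is that prices in later rounds depend on what was sold earlier, and this destroys the independence that the doubly exponential spacing needs. We restore it by drawing two sold sets in each round and showing only one of them to the search.

\medskip
\noindent\textbf{Main Result II:} There is an instance with two $q$-partitioning buyers, arriving in a known order, on which every price vector obtains only an $O\big((\frac{\log\log\log\log m}{\log\log\log m})^{\gamma_q}\big)$ fraction of the optimal welfare (Theorem~\ref{thm:negative}).

\medskip
This is a bound on all static anonymous item prices, whatever the method of analysis. In the instance, the second buyer holds almost all of the welfare. At each scale of prices, the first buyer removes a small pseudorandom fraction of the cheap items. We arrange that no few price vectors can, between them, leave every item both unsold and cheap. This allows the second buyer to have a large value for $[m]$ and yet a small value for anything she actually buys.

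\subsection{Related Work}

\noindent\textbf{Subadditive prophet inequalities.} The closest works are~\cite{DKL20} and~\cite{BW23}. From~\cite{FGL15,DKL20} we take the accounting of welfare as revenue plus utility (Lemma~\ref{lem:welfare}). From~\cite{DKL20} we also take the idea that intersecting independent sold sets squares the selling probability, which~\cite{BW23} extends to many sets. It is shown in~\cite{DKL20} that $\log\log m$ is optimal within their framework, where all items share one probability. Our analysis leaves that framework. For general online allocation, the ratio $1/6$ of~\cite{CC23}, proved by a fixed point argument, has been made efficient~\cite{MNP26} and improved to $1/4$~\cite{KMRS26}. These rules can be implemented with personalized dynamic bundle prices. Main Result II therefore separates such prices from static item prices by an unbounded factor.

\medskip
\noindent\textbf{The partitioning interpolation.} The distance from subadditive to XOS is $\Theta(\log m)$~\cite{BR11}, and~\cite{BW23} extends this to $\Theta(\log N)$ for covers on $N$ blocks. This is the case $q=2$ of Theorem~\ref{thm:closeness}. Li and Sun~\cite{LS26} study maximin shares for $q$-partitioning valuations.

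\medskip
\noindent\textbf{Tools.} Item-by-item binary search has been used to learn prices in truthful auctions~\cite{AS19,AKS21}. Our search is over probabilities and occurs only in the analysis. The weighted median rule that makes it robust is classical~\cite{BZ74,LW94}. The recursion in Theorem~\ref{thm:closeness} iterates a cover considered in~\cite{BW23}, in the spirit of Valiant's amplification~\cite{Val84}. Main Result II uses digraphs of large girth in which every small set of vertices is dominated. Their existence was proved by Anbalagan et al.~\cite{AHL15}; we give a direct construction because we need a labeled version with a size bound. Defining a late buyer through minimum-cost covers is also the approach of the constant-factor impossibility results in~\cite{CZ26,KMRS26}.

\subsection{Summary and Roadmap}
Section~\ref{sec:prelim} fixes the model, and Section~\ref{sec:structure} proves the two structural statements. Sections~\ref{sec:positive} and~\ref{sec:negative} prove Main Results I and II. Section~\ref{sec:conclusion} lists open problems. Two routine calculations are in the appendices.

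\section{Preliminaries}\label{sec:prelim}

All valuations $v:2^{[m]}\to\mathbb{R}_{\ge0}$ are monotone and satisfy $v(\emptyset)=0$. For a vector $p$, we write $p(S)=\sum_{j\in S}p_j$. We assume that $m$ exceeds a suitable absolute constant. All asymptotic notation hides absolute constants, which in particular do not depend on $q$.

\medskip
\noindent\textbf{Valuation Classes.} A valuation is \emph{subadditive} if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. A \emph{fractional cover} of $[N]$ is a family of weights $\alpha(I)\ge0$, for $I\subseteq[N]$, with $\sum_{I\ni i}\alpha(I)\ge1$ for every $i\in[N]$. Given sets $S_1,\dots,S_N$, we write $S_I=\bigcup_{i\in I}S_i$.

\begin{definition}[\cite{BW23}]\label{def:qpart}
For an integer $q\ge2$, a valuation $v$ is \emph{$q$-partitioning}, written $v\in\classqm$, if
$$v(S)\le\sum_{I\subseteq[q]}\alpha(I)\,v(S_I)$$
for every $S\subseteq[m]$, every partition $(S_1,\dots,S_q)$ of $S$ into possibly empty blocks, and every fractional cover $\alpha$ of $[q]$.
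\end{definition}

The classes shrink as $q$ grows. The class $\mathcal{Q}(2,[m])$ consists of the subadditive valuations, and $\mathcal{Q}(m,[m])$ of the XOS valuations~\cite{BW23}. It is immediate from the definition that $\classqm$ is closed under taking sums and expectations, and under replacing $v$ with $S\mapsto v(O\cap S)$ for a fixed set $O$.

\medskip
\noindent\textbf{Posted Price Mechanisms.} There are $n$ buyers with independent valuations $v_i\sim\mathcal{D}_i$. Let $(O_1,\dots,O_n)$ be a welfare-maximizing allocation for the realized valuations, and let $\opt=\expect[\sum_iv_i(O_i)]$, which we assume to be finite. The seller knows the distributions and posts $p\in\mathbb{R}_{\ge0}^m$. On arrival, buyer $i$ takes a set $S$ of unsold items maximizing $v_i(S)-p(S)$. An adversary chooses the order and breaks ties. It may use the prices and the valuations of buyers who have already arrived, but not those of the others.

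Let $\ratio(q,m)$ be the supremum of all $c$ such that every instance with valuations in $\classqm$ has prices guaranteeing expected welfare at least $c\cdot\opt$.

\section{The Distance Between Partitioning Classes}\label{sec:structure}

\begin{theorem}\label{thm:closeness}
Let $v\in\classqm$. For every partition $(S_1,\dots,S_N)$ of a set $S$ and every fractional cover $\alpha$ of $[N]$,
$$v(S)\le42\,(\log2N)^{\gamma_q}\sum_{I\subseteq[N]}\alpha(I)\,v(S_I).$$
\end{theorem}

\begin{proof}
The function $I\mapsto v(S_I)$ is $q$-partitioning on $[N]$, so we may assume that $S=[N]$ and that the blocks are single items. Let $A=\sum_I\alpha(I)v(I)$. We construct random sets $X_1,X_2,\dots$ whose expected values grow slowly, while the probability of missing an item falls doubly exponentially.

Select each $I$ independently with probability $1-e^{-3\alpha(I)}\le3\alpha(I)$, and let $X_1$ be the union of the selected sets. Subadditivity gives $\expect[v(X_1)]\le3A$. Each item is missed with probability at most $e^{-3}\le2^{-4}$.

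Given $X_t$, let $r=\min\{q,2^t\}$ and take independent copies $X_t^1,\dots,X_t^r$. Let $X_{t+1}$ consist of the items missed by at most one copy. Partition $X_{t+1}$ into $P_1,\dots,P_r$ by putting an item missed by $X_t^i$ in $P_i$, and an item missed by no copy in $P_1$. Then $X_{t+1}\setminus P_i\subseteq X_t^i$. Weight $\frac1{r-1}$ on each set $[r]\setminus\{i\}$ is a fractional cover of $[r]$, and $r\le q$. Hence $v(X_{t+1})\le\frac1{r-1}\sum_iv(X_t^i)$, and
$$\expect[v(X_{t+1})]\le\frac{r}{r-1}\,\expect[v(X_t)]\le\frac{2^{\gamma_q}}{1-2^{-t}}\,\expect[v(X_t)].$$
Also, $\prob[j\notin X_{t+1}]\le\binom r2\prob[j\notin X_t]^2\le2^{2t-1}\,\prob[j\notin X_t]^2$. By induction, $\prob[j\notin X_t]\le2^{-(2^{t-1}+2t+1)}$.

Take $t=\lceil\log\log2N\rceil$. Each item is missed by $X_{t+1}$ with probability at most $1/(2N)$, so $X_{t+1}=[N]$ with probability at least $1/2$. Since $\prod_{u\ge1}(1-2^{-u})^{-1}<3.5$ and $2^{\gamma_qt}\le2(\log2N)^{\gamma_q}$, we get
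$$v([N])\le2\,\expect[v(X_{t+1})]\le2\cdot3.5\cdot2(\log2N)^{\gamma_q}\cdot3A.\qedhere$$
\end{proof}

We now turn to constructing valuations.

\begin{proposition}\label{prop:power}
If $g$ is a subadditive valuation, then $g^{\gamma_q}$ is $q$-partitioning.
\end{proposition}

\begin{proof}
Write $\gamma=\gamma_q$. In Appendix~\ref{app:calculus}, we show that there is a $\beta\in(0,1]$ with
\begin{equation}\label{eq:calculus}
(1+y)^\gamma\le1+\frac{y^\beta}{q-1}\qquad\text{for all }y>0.
\end{equation}
Fix a partition $(S_1,\dots,S_q)$ of $S$. The case $g(S)=0$ is trivial, so we rescale to $g(S)=1$. Give block $i$ the price $\pi_i=g(S_i)^\beta/\sum_{i'}g(S_{i'})^\beta$. It suffices to show that $\pi(I)\le g(S_I)^\gamma$ for every $I\subseteq[q]$, since then every fractional cover satisfies $\sum_I\alpha(I)g(S_I)^\gamma\ge\sum_I\alpha(I)\pi(I)\ge1$.

Let $t=g(S_I)$. The claim is clear for $t\in\{0,1\}$. Otherwise $I\ne[q]$, and monotonicity gives $\sum_{i\in I}g(S_i)^\beta\le(q-1)t^\beta$. Subadditivity and $\beta\le1$ give $\sum_{i\notin I}g(S_i)^\beta\ge(\sum_{i\notin I}g(S_i))^\beta\ge(1-t)^\beta$. Applying~\eqref{eq:calculus} with $y=(1-t)/t$,
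$$\pi(I)\le\Big(1+\frac{y^\beta}{q-1}\Big)^{-1}\le(1+y)^{-\gamma}=t^\gamma.\qedhere$$
\end{proof}

It follows that Theorem~\ref{thm:closeness} is tight up to the constant. As in~\cite{BR11}, let the items be the $N=2^d-1$ nonzero vectors of $\mathbb{F}_2^d$. Let $g(S)$ be the least number of sets $\{y:y\cdot z=1\}$, for $z\neq0$, that cover $S$. Then $g([N])=d$, while weight $2^{1-d}$ on each of these sets is a fractional cover of total weight below $2$. So the $q$-partitioning valuation $g^{\gamma_q}$ violates a fractional cover inequality by a factor of at least $d^{\gamma_q}/2$.

\section{Main Result I: Posted Price Mechanisms}\label{sec:positive}

\begin{theorem}\label{thm:positive}
For all $q\ge2$, we have $\ratio(q,m)=\Omega\big((\log\log\log m)^{-\gamma_q}\big)$.
\end{theorem}

Fix an instance. For prices $p$ and a set $T$ of unavailable items, define
$$U(p,T)=\sum_{i=1}^n\expect\Big[\max_{S\subseteq[m]\setminus T}\big(v_i(S)-p(S)\big)\Big],\qquad G(p)=\min_{T\subseteq[m]}\big\{p(T)+U(p,T)\big\},$$
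and let $G^*=\sup_pG(p)$. The function $U$ is non-negative, bounded, and continuous in $p$, and $G^*$ is finite because $G(p)\le U(p,\emptyset)$. The first step is standard~\cite{FGL15,DKL20}.

\begin{lemma}\label{lem:welfare}
The prices $p$ obtain expected welfare at least $G(p)$.
\end{lemma}

\begin{proof}
Write $U=\sum_iU_i$, with one term for each buyer. Let $T_i$ be the set sold before buyer $i$ arrives, and let $T\supseteq T_i$ be the set sold in the end. Since $T_i$ is independent of $v_i$, the expected utility of buyer $i$ is $\expect[U_i(p,T_i)]\ge\expect[U_i(p,T)]$. Adding the revenue, the expected welfare is at least $\expect[p(T)+U(p,T)]\ge G(p)$.
\end{proof}

It remains to bound $\opt$ in terms of $G^*$. Let
$$W(S)=\expect\Big[\sum_iv_i(O_i\cap S)\Big].$$
Then $W$ is $q$-partitioning and $W([m])=\opt$. The sets $O_i\cap S$ are disjoint, and buyer $i$ may choose $O_i\cap S$ whenever $S$ is available. Therefore
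\begin{equation}\label{eq:W}
W(S)\le p(S)+U(p,T)\qquad\text{whenever }S\cap T=\emptyset.
\end{equation}
Our plan is to cover $[m]$ by a few sets to which~\eqref{eq:W} applies with a right-hand side of $O(G^*)$. The next lemma supplies the pairs $(p,T)$. It lets us prescribe a different selling probability for every item.

\begin{lemma}\label{lem:clearing}
For every $z\in(0,1]^m$, there are prices $p$ and a distribution $\mu$ over subsets of $[m]$ such that $\prob_{T\sim\mu}[j\in T]\le z_j$ for all $j$, and
$$\sum_jp_jz_j+\expect_{T\sim\mu}[U(p,T)]\le G^*.$$
\end{lemma}

\begin{proof}
Fix $P>G^*/\min_jz_j$, and write $y_j(\mu)=\prob_{T\sim\mu}[j\in T]$. Consider a game in which one player picks $p\in[0,P]^m$ to maximize $\sum_jp_j(y_j(\mu)-z_j)$, and the other picks $\mu$ to minimize $\expect_{T\sim\mu}[p(T)+U(p,T)]$. The strategy sets are compact and convex. Each objective is continuous, and linear in the player's own strategy. By Kakutani's fixed point theorem, there is an equilibrium $(p,\mu)$. At it,
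$$\sum_jp_jy_j(\mu)+\expect_{T\sim\mu}[U(p,T)]=G(p)\le G^*.$$
If $y_j(\mu)>z_j$, then $p_j=P$ and the left side exceeds $G^*$, which is impossible. If $y_j(\mu)<z_j$, then $p_j=0$. Hence $y_j(\mu)\le z_j$ and $p_jy_j(\mu)=p_jz_j$ for all $j$.
\end{proof}

\subsection{A Detour: Robust Binary Search}

A searcher repeatedly names a level in $[K]$ and is told either ``sold'' or ``free.'' The answers are arbitrary and need not be consistent. For $k\in[K]$, let $\sold(k)$ count the rounds with answer ``sold'' at a level $\ge k$. Let $\free(k)$ count the rounds with answer ``free'' at a level $\le k$.

\begin{lemma}\label{lem:search}
Let $r\ge\log K$ be an integer. There is a deterministic searcher such that, after $8r$ rounds, $\sold(k)+\free(k)\ge2r$ for every $k\in[K]$.
\end{lemma}

\begin{proof}
Start with weight $1$ on each level. In each round, name a weighted median $\ell$, so that the levels $\le\ell$ carry at least half of the total weight, and so do the levels $\ge\ell$. On ``sold,'' halve the weights of all levels $\le\ell$. On ``free,'' halve the weights of all levels $\ge\ell$. Each round multiplies the total weight by at most $3/4$, and level $k$ ends with weight $2^{-\sold(k)-\free(k)}$. This weight is therefore at most $K(3/4)^{8r}\le2^r\cdot8^{-r}=2^{-2r}$.
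\end{proof}

\subsection{Proof of Theorem~\ref{thm:positive}}

Set $K=\lceil\log\log m\rceil$, $r=\max\{8,\lceil\log K\rceil\}$, and $R=8r$. Level $k\in[K]$ stands for the probability $x_k=2^{-2^{k+1}}$. Thus $x_1=1/16$, $x_{k+1}=x_k^2$, and $x_K\le m^{-2}$. Fix one output of Lemma~\ref{lem:clearing} for each input $z$, and consider the following experiment.

\begin{tcolorbox}[colback=black!5!white,colframe=black!75!black,title={Parallel Search with Hidden Samples}]
\textbf{Initialize:} Give each item its own copy of the searcher from Lemma~\ref{lem:search}.

\textbf{Iteration:} For $t=1,\dots,R$:
\begin{itemize}[noitemsep,topsep=2pt]
\item Let $\ell_j^t$ be the level named by the searcher of item $j$, and set $z_j^t=x_{\ell_j^t}$.
\item Let $(p^t,\mu^t)$ be the output of Lemma~\ref{lem:clearing} for $z^t$.
\item Draw a \emph{public} set $T^t$ and a \emph{hidden} set $H^t$ independently from $\mu^t$.
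\item Answer ``sold'' to the searcher of item $j$ if $j\in T^t$, and ``free'' otherwise.
\end{itemize}
\end{tcolorbox}

Let $\mathcal{T}=(T^1,\dots,T^R)$. It determines all levels, prices, and distributions $\mu^t$. The hidden sets never affect the search, so conditionally on $\mathcal{T}$ they are independent, with $H^t\sim\mu^t$.

\medskip
\noindent\textbf{Locating each item.} Let $\mathcal{E}$ be the event that no searcher is ever told ``sold'' at level $K$. It is determined by $\mathcal{T}$, and $\prob[\mathcal{E}]\ge1-Rmx_K\ge1/2$.

Suppose that $\mathcal{E}$ holds, and let $\sold_j,\free_j$ be the counts for item $j$. Then $\sold_j(K)=0$, so $\free_j(K)\ge2r$. Let $k_j$ be the smallest level with $\free_j(k_j)\ge r$. If $k_j>1$, Lemma~\ref{lem:search} gives $\sold_j(k_j-1)\ge r$. In that case, let $J_j$ be the first $r$ rounds $t$ with $j\in T^t$ and $\ell_j^t\ge k_j-1$. Both $k_j$ and $J_j$ are determined by $\mathcal{T}$.

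Call $j$ \emph{flagged} if $k_j=1$, or if $k_j>1$ and $j\in H^t$ for at least $r/2$ of the rounds $t\in J_j$. We claim that, on $\mathcal{E}$,
\begin{equation}\label{eq:flag}
\prob[j\text{ is flagged}\mid\mathcal{T}]\le16\,x_{k_j}.
\end{equation}
If $k_j=1$, the right side equals $1$. Otherwise, put $x=x_{k_j-1}\le1/16$. Given $\mathcal{T}$, the events $\{j\in H^t\}$ for $t\in J_j$ are independent, and each has probability at most $x$. So $j$ is flagged with probability at most $2^rx^{r/2}=(4x)^{r/2}\le x^{r/4}\le x^2=x_{k_j}$.

\medskip
\noindent\textbf{The covering sets.} For each round $t$, define
$$A^t=T^t\setminus H^t,\qquad B^t=\{j\notin T^t:\ j\text{ is flagged and }\ell_j^t\le k_j\},$$
with $B^t=\emptyset$ if $\mathcal{E}$ fails. The set $A^t$ avoids $H^t$ and lies in $T^t$. By~\eqref{eq:W} and Lemma~\ref{lem:clearing}, applied conditionally on the earlier rounds,
$$\expect[W(A^t)]\le\expect\big[p^t(T^t)+U(p^t,H^t)\big]\le G^*.$$
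The set $B^t$ avoids $T^t$. Since $\ell_j^t\le k_j$ implies $x_{k_j}\le z_j^t$, inequality~\eqref{eq:flag} gives $\prob[j\in B^t\mid\mathcal{T}]\le16z_j^t$. As $p^t$ is determined by $\mathcal{T}$,
$$\expect[W(B^t)]\le\expect\Big[16\sum_jp_j^tz_j^t+U(p^t,T^t)\Big]\le16\,G^*.$$

\noindent\textbf{Combining the sets.} On $\mathcal{E}$, a flagged item lies in $\free_j(k_j)\ge r$ of the sets $B^t$. An unflagged item lies in $A^t$ for at least $r/2$ rounds $t\in J_j$. So weight $2/r$ on each of the $2R$ sets covers every item fractionally. These sets cut $[m]$ into $N\le2^{2R}$ blocks, and each set is a union of blocks. Applying Theorem~\ref{thm:closeness} to $W$,
$$\opt\cdot\one_{\mathcal{E}}\le42\,(2R+1)^{\gamma_q}\cdot\frac2r\sum_{t=1}^R\big(W(A^t)+W(B^t)\big).$$
Taking expectations gives $\frac12\opt\le42\cdot16\cdot17\cdot(2R+1)^{\gamma_q}\,G^*$. Finally, $R=O(\log\log\log m)$, and by Lemma~\ref{lem:welfare} some price vector obtains welfare at least $G^*/2$. This proves the theorem.\qed

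\section{Main Result II: The Limits of Item Prices}\label{sec:negative}

\begin{theorem}\label{thm:negative}
For all $q\ge2$, we have
$$\ratio(q,m)=O\left(\Big(\frac{\log\log\log\log m}{\log\log\log m}\Big)^{\gamma_q}\right).$$
This holds even with two buyers, a known arrival order, and ties broken in the seller's favor.
\end{theorem}

Our bound holds for each price vector separately, so randomizing the prices does not help. Since $\gamma_q=\Theta(1/q)$, Theorems~\ref{thm:positive} and~\ref{thm:negative} together locate the threshold for a constant ratio.

\begin{corollary}
For $q=q(m)$, we have $\ratio(q,m)=\Omega(1)$ if and only if $q=\Omega(\log\log\log\log m)$.
\end{corollary}

We deduce Theorem~\ref{thm:negative} from the following statement.

\begin{proposition}\label{prop:instance}
There is an absolute constant $c_0\ge1$ with the following property. Let $2\le q\le C$ be integers, and suppose that $\log\log\log m\ge c_0C\log C$. Then there is an instance with two $q$-partitioning buyers and a fixed order in which $\opt\ge C^{\gamma_q}$, but every price vector obtains expected welfare at most $5$, however ties are broken.
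\end{proposition}

Indeed, take $C=\lfloor\log\log\log m/(c_0\log\log\log\log m)\rfloor$. If $q\le C$, the proposition gives $\ratio(q,m)\le5C^{-\gamma_q}$. If $q>C$, then $C^{\gamma_q}\le C^{3/C}\le8$, and the theorem is trivial.

The rest of the section proves Proposition~\ref{prop:instance}. We redefine $K$ and $x_k$, and set
$$K=(8C)^C+1,\qquad x_k=K^{-(2C)^k},\qquad\theta_k=\frac1{2KCx_k}\qquad(k\in[K]),$$
$$\delta=x_K^C,\qquad L=\delta^{-7},\qquad\Lambda=C^2L^C.$$
Using $x_{k+1}=x_k^{2C}$, $x_1\le K^{-4}$, and $K\ge64C^2$, one checks that
\begin{equation}\label{eq:params}
\sum_kx_k\le1,\qquad\theta_1\ge2,\qquad\theta_{k+1}\ge4\theta_k,\qquad x_k^C\,\theta_{k+1}\ge8C,\qquad\delta\le K^{-8}.
\end{equation}

Here is the idea. The first buyer picks a \emph{seed}, which specifies a pseudorandom $x_k$ fraction of the items for each $k$. She is willing to pay $\theta_k/m$ for each item in the $k$-th fraction. Any one price vector is correlated with only a few seeds. The danger is a circular family of price vectors, each tailored to the seeds that the others trigger. We exclude this by making the buyer's seed point, in a digraph without short cycles, to all seeds that are correlated with her bundle.

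\subsection{A Combinatorial Detour: Seeds and Influence}

\begin{lemma}\label{lem:digraph}
There is a digraph on a set $\Sigma$ of \emph{seeds}, each carrying a label in $[\Lambda]$, such that every label is used, $\ln|\Sigma|\le2L^C\ln(\Lambda+1)$, and:
\begin{enumerate}[label=(\roman*),noitemsep]
\item There is no directed cycle of length at most $C$.
\item For every $I\subseteq\Sigma$ with $|I|\le L$, all but at most $\Lambda/C$ labels $a$ are \emph{good for $I$}. This means that no seed of $I$ has label $a$, and some seed with label $a$ has an arc to every seed of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
A seed with label $a$ is a tuple $(A_0,\dots,A_C)$ of subsets of $[\Lambda]$ such that $A_0=\{a\}$, and such that $|A_i|\le L^i$ and $a\notin A_i$ for $i\in[C]$. There are at most $(\Lambda+1)^{1+L+\dots+L^C}$ seeds. Draw an arc $s\to t$ if $A_{i-1}(t)\subseteq A_i(s)$ for all $i\in[C]$.

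A cycle $s_0\to s_1\to\dots\to s_d=s_0$ with $1\le d\le C$ would give $A_0(s_0)=A_0(s_d)\subseteq A_1(s_{d-1})\subseteq\dots\subseteq A_d(s_0)$, which is forbidden. This proves (i).

For (ii), put $A_i=\bigcup_{t\in I}A_{i-1}(t)$ for $i\in[C]$, so that $|A_i|\le L^i$. At most $CL^C=\Lambda/C$ labels lie in $A_1\cup\dots\cup A_C$. Any other label $a$ is good, because $A_1$ contains the labels of $I$, and $(\{a\},A_1,\dots,A_C)$ is a seed with an arc to every seed of $I$.
\end{proof}

Each seed $s$ will come with a function $h_s:[m]\to\{0,1,\dots,K\}$. A \emph{pattern} $\sigma$ is a map from a set $\dom\sigma$ of at most $C$ seeds to $[K]$. For a pattern $\sigma$ and $f:[m]\to\mathbb{R}$, define
$$Z_\sigma=\{j:h_s(j)=\sigma(s)\ \ \forall s\in\dom\sigma\},\qquad x_\sigma=\prod_{s\in\dom\sigma}x_{\sigma(s)},\qquad\avg{f}_\sigma=\frac1{mx_\sigma}\sum_{j\in Z_\sigma}f(j).$$
Note that $x_\sigma\ge\delta$. One should think of $\avg f_\sigma$ as the average of $f$ over $Z_\sigma$. We identify sets with their indicator functions. We write $(t,k)$ for the pattern $t\mapsto k$, and $\sigma+(t,k)$ for the extension of $\sigma$ by $t\mapsto k$.

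\begin{definition}
Let $|\dom\sigma|<C$ and $t\notin\dom\sigma$. The seed $t$ \emph{influences $f$ at $\sigma$} if $|\avg f_{\sigma+(t,k)}-\avg f_\sigma|>\delta^2$ for some $k\in[K]$. It \emph{influences $f$} if it does so at some $\sigma$.
\end{definition}

\begin{lemma}\label{lem:random}
If $m\ge m_0:=32C\delta^{-12}\ln(2K|\Sigma|)$, then the functions $h_s$ can be chosen so that:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $|\avg1_\sigma-1|\le\delta^2$ for every pattern $\sigma$.
\item Every $f:[m]\to[0,1]$ is influenced by at most $2C\delta^{-6}$ seeds.
\end{enumerate}
\end{lemma}

A random choice works, as we verify in Appendix~\ref{app:random}. By Lemma~\ref{lem:digraph}, $m_0=\delta^{-O(C)}$. Since $\log(1/\delta)=C(2C)^K\log K$, we get $\log\log m_0=O(K\log C)$ and $\log\log\log m_0=O(C\log C)$. Thus $m\ge m_0$ if $c_0$ is large enough. We fix such functions $h_s$ from now on.

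\subsection{The First Buyer}

Set $\theta_0=0$. For a seed $s$, let $w_s$ be the additive valuation with $w_s(j)=\theta_{h_s(j)}/m$. By Lemma~\ref{lem:random}(i),
$$w_s([m])=\sum_{k\in[K]}\theta_kx_k\avg1_{(s,k)}\le1/C.$$
Call a set $B$ \emph{admissible for $s$} if there is an arc $s\to t$ whenever $t$ influences $B$ at a pattern whose domain contains $s$. The empty set is admissible for every seed.

The first buyer draws a uniformly random label $a\in[\Lambda]$. Her valuation is $w^a(\emptyset)=0$ and, for $T\ne\emptyset$,
$$w^a(T)=1+\max\{w_s(B):\ s\text{ has label }a,\ B\subseteq T,\ B\text{ is admissible for }s\}.$$
This function is monotone. On nonempty sets, $1\le w^a\le1+1/C\le2^{\gamma_q}$, because $q\le C$. Hence $(w^a)^{1/\gamma_q}$ takes values in $[1,2]$ on nonempty sets, and so it is subadditive. By Proposition~\ref{prop:power}, $w^a$ is $q$-partitioning.

For prices $p$, let $I(p)$ be the set of seeds that influence at least one of the $3K$ functions
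$$j\mapsto\one[mp_j\le\theta_k],\qquad j\mapsto\one[mp_j\le\theta_k/2],\qquad f_k:j\mapsto(1-mp_j/\theta_k)^+\qquad(k\in[K]).$$
By Lemma~\ref{lem:random}(ii), $|I(p)|\le6KC\delta^{-6}\le L$. So the label $a$ is good for $I(p)$ with probability at least $1-1/C$. Call $(p,T)$ a \emph{record} if $T$ maximizes $w^a(T)-p(T)$ for some label $a$ that is good for $I(p)$.

The next lemma shows that in a record, the buyer behaves almost like an additive buyer $w_s$.

\begin{lemma}\label{lem:demand}
For every record $(p,T)$, there are a seed $s\notin I(p)$ and a set $B\subseteq T$, admissible for $s$, with at most $\delta^2m$ \emph{errors}. Here an error is an item $j$ with $k=h_s(j)\ge1$ such that either
$$j\notin B\ \text{ and }\ mp_j\le\theta_k/2,\qquad\text{or}\qquad j\in B\ \text{ and }\ mp_j\ge2\theta_k.$$
\end{lemma}

\begin{proof}
Let $a$ be the good label of the record. For a seed $s$, the best utility of the additive buyer $w_s$ is
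$$u_s=\sum_j(w_s(j)-p_j)^+=\frac1{2KC}\sum_{k\in[K]}\avg{f_k}_{(s,k)}.$$
No seed with label $a$ lies in $I(p)$. For such a seed, $\avg{f_k}_{(s,k)}$ is within $\delta^2$ of the average of $f_k$ over $[m]$. Hence $|u_s-u_{s'}|\le\delta^2$ for any two seeds $s,s'$ with label $a$.

Let $s^*$ have label $a$ and an arc to every seed of $I(p)$. Define
$$B^*=\{j:h_{s^*}(j)\ge1\text{ and }mp_j\le\theta_{h_{s^*}(j)}\},$$
so that $w_{s^*}(B^*)-p(B^*)=u_{s^*}$. If $\sigma(s^*)=k$, then $B^*$ agrees on $Z_\sigma$ with $\{j:mp_j\le\theta_k\}$. So any seed that influences $B^*$ at $\sigma$ lies in $I(p)$. This shows that $B^*$ is admissible for $s^*$.

If $B^*=\emptyset$, then the pair $(s^*,\emptyset)$ has no errors and we are done. Otherwise, $w^a(T)-p(T)\ge w^a(B^*)-p(B^*)\ge1+u_{s^*}$, so $T\ne\emptyset$. Let $(s,B)$ attain the maximum in the definition of $w^a(T)$. Then $w_s(B)-p(B)\ge u_{s^*}\ge u_s-\delta^2$. Equivalently,
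$$\sum_{j\notin B}(w_s(j)-p_j)^++\sum_{j\in B}(p_j-w_s(j))^+\le\delta^2.$$
Each error contributes at least $\theta_1/(2m)\ge1/m$ to the left side.
\end{proof}

\subsection{Few Records Cannot Cover the Items Cheaply}

\begin{lemma}\label{lem:nocover}
Let $(p^i,T_i)$ be a family of at most $C$ records. If sets $S_i\subseteq[m]\setminus T_i$ cover $[m]$, then $\sum_ip^i(S_i)\ge2C$.
\end{lemma}

\begin{proof}
We will find many items that, in every record, are either sold or expensive. Lemma~\ref{lem:demand} gives each record $i$ a seed and a set $B_i\subseteq T_i$. There are $d\le C$ distinct seeds among these. By Lemma~\ref{lem:digraph}(i) they induce an acyclic digraph. So we can list them as $s_1,\dots,s_d$ with no arc from $s_\ell$ to $s_{\ell'}$ when $\ell<\ell'$. Let $N_\ell$ be the set of records with seed $s_\ell$.

\medskip
\noindent\emph{Choosing a pattern.} We construct nested intervals $[\tau_\ell,\kappa_\ell]$ with integer endpoints and lengths $\kappa_\ell-\tau_\ell=(8C)^{C-\ell}$, starting from $[\tau_0,\kappa_0]=[1,K]$. Let $\sigma_\ell$ denote the pattern $s_1\mapsto\tau_1,\dots,s_\ell\mapsto\tau_\ell$. Given the intervals up to $\ell-1$, define
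$$F_\ell(k)=\sum_{i\in N_\ell}\avg{B_i}_{\sigma_{\ell-1}+(s_\ell,k)}\in[0,2|N_\ell|].$$
Cut $[\tau_{\ell-1},\kappa_{\ell-1}]$ into $8C$ consecutive intervals of equal length, with adjacent intervals sharing an endpoint. The increments of $F_\ell$ across them sum to at most $2|N_\ell|$. So we can choose one of them as $[\tau_\ell,\kappa_\ell]$ with
\begin{equation}\label{eq:window}
F_\ell(\kappa_\ell)-F_\ell(\tau_\ell)\le\frac{|N_\ell|}{4C}.
\end{equation}
Put $\sigma=\sigma_d$ and $\tau=\tau_d$. By nesting, $\tau_\ell\le\tau<\kappa_\ell$ for all $\ell$. In particular, $x_\sigma\ge x_\tau^C$.

\medskip
\noindent\emph{Few items of $Z_\sigma$ are cheap and unsold.} Fix $i\in N_\ell$, and let $Q_i=\{j:mp_j^i\le\theta_{\kappa_\ell}/2\}$. Let $\sigma'$ be $\sigma$ with its value at $s_\ell$ changed from $\tau_\ell$ to $\kappa_\ell$. We make three observations.
\begin{enumerate}[label=(\alph*)]
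\item Every item of $Z_\sigma\cap(B_i\setminus Q_i)$ is an error for record $i$, because $\theta_{\kappa_\ell}/2\ge2\theta_{\tau_\ell}$. So is every item of $Z_{\sigma'}\cap(Q_i\setminus B_i)$. Since $x_\sigma,x_{\sigma'}\ge\delta$, we get $\avg{B_i\setminus Q_i}_\sigma\le\delta$ and $\avg{Q_i\setminus B_i}_{\sigma'}\le\delta$.
\item The seed $s_\ell$ is not in $I(p^i)$, so it does not influence $Q_i$. Comparing $\sigma$ and $\sigma'$ with the pattern that omits $s_\ell$ gives $|\avg{Q_i}_\sigma-\avg{Q_i}_{\sigma'}|\le2\delta^2$.
\item The set $B_i$ is admissible for $s_\ell$, and $s_\ell$ has no arc to any of $s_{\ell+1},\dots,s_d$. Adding these seeds to the pattern one at a time gives
$$\big|\avg{B_i}_\sigma-\avg{B_i}_{\sigma_{\ell-1}+(s_\ell,\tau_\ell)}\big|\le C\delta^2,\qquad\big|\avg{B_i}_{\sigma'}-\avg{B_i}_{\sigma_{\ell-1}+(s_\ell,\kappa_\ell)}\big|\le C\delta^2.$$
\end{enumerate}
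Using (a) and (b), and then (c) together with $(2C+2)\delta\le1$,
\begin{align*}
\avg{Q_i\setminus B_i}_\sigma&=\avg{Q_i}_\sigma-\avg{B_i}_\sigma+\avg{B_i\setminus Q_i}_\sigma\\
&\le\avg{B_i}_{\sigma'}-\avg{B_i}_\sigma+2\delta+2\delta^2\\
&\le\avg{B_i}_{\sigma_{\ell-1}+(s_\ell,\kappa_\ell)}-\avg{B_i}_{\sigma_{\ell-1}+(s_\ell,\tau_\ell)}+3\delta.
\end{align*}
Summing over all records and applying~\eqref{eq:window}, we obtain $\sum_i\avg{Q_i\setminus B_i}_\sigma\le\frac14+3C\delta$.

\medskip
\noindent\emph{Paying for the remaining items.} Let $Y=Z_\sigma\setminus\bigcup_i(Q_i\setminus B_i)$. Then $\avg Y_\sigma\ge1-\delta^2-\frac14-3C\delta\ge\frac12$, so $|Y|\ge mx_\tau^C/2$. Each $j\in Y$ belongs to some $S_i$. Then $j\notin B_i$, and hence $j\notin Q_i$. Since $\kappa_\ell\ge\tau+1$ for all $\ell$, this gives $p_j^i>\theta_{\tau+1}/(2m)$. By~\eqref{eq:params},
$$\sum_ip^i(S_i)\ge\frac{x_\tau^C\,\theta_{\tau+1}}4\ge2C.\qedhere$$
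\end{proof}

\subsection{The Second Buyer and Proof of Proposition~\ref{prop:instance}}

For $S\subseteq[m]$, define
$$g(S)=\min\Big\{C,\ \inf\sum_{i=1}^d\Big(1+\frac{p^i(S_i)}2\Big)\Big\}.$$
The infimum is over all $d\ge0$, all records $(p^1,T_1),\dots,(p^d,T_d)$, and all sets $S_i\subseteq[m]\setminus T_i$ whose union contains $S$. The function $g$ is monotone and $g(\emptyset)=0$. It is subadditive because covers can be concatenated. A cover of $[m]$ with $d>C$ costs more than $C$, and one with $d\le C$ costs at least $C$ by Lemma~\ref{lem:nocover}. Hence $g([m])=C$.

The second buyer has the deterministic valuation $v=g^{\gamma_q}$, which is $q$-partitioning by Proposition~\ref{prop:power}. Giving her all items shows that $\opt\ge C^{\gamma_q}$.

Now fix any prices $p$. Let the first buyer take $T$, and let the second buyer then take $S\subseteq[m]\setminus T$. The first buyer's value is at most $2$. If her label is good for $I(p)$, then $(p,T)$ is a record, and so
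$$v(S)\le\Big(1+\frac{p(S)}2\Big)^{\gamma_q}\le1+\frac{p(S)}2\le1+\frac{v(S)}2.$$
The last step holds because the second buyer's utility is non-negative. Thus $v(S)\le2$. The label fails to be good with probability at most $1/C$, and even then $v(S)\le C$. The expected welfare is therefore at most $2+2+1=5$.\qed

\section{Conclusion}\label{sec:conclusion}

For every fixed $q$, the best competitive ratio of static anonymous item prices for $q$-partitioning buyers is $(\log\log\log m)^{-\gamma_q+o(1)}$. Three questions remain open.

\medskip
\noindent\textbf{The last factor.} Our two bounds differ by a factor $(\log\log\log\log m)^{\gamma_q}$. The gap arises because Lemma~\ref{lem:search} shrinks the range of levels by a constant factor per round, whereas Lemma~\ref{lem:nocover} gives up a factor $8C$ per record. We do not know which bound is the truth.

\medskip
\noindent\textbf{Computing the prices.} Theorem~\ref{thm:positive} is existential, as Lemma~\ref{lem:clearing} relies on a fixed point. It would be interesting to obtain the same ratio in polynomial time with demand queries.

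\medskip
\noindent\textbf{Complete information and random order.} The proof of Theorem~\ref{thm:negative} uses that the seller does not know the first buyer's label, and that this buyer arrives first. It does not determine the best ratio for known valuations, or for buyers arriving in random order.

\appendix

\section{The Power Inequality}\label{app:calculus}

\begin{proof}[Proof of~\eqref{eq:calculus}]
Let $\Phi(z)=\ln\big((1+e^z)^\gamma-1\big)$. With $t=1/(1+e^z)$, differentiation gives
$$\Phi'(z)=\gamma\cdot\frac{1-t}{1-t^\gamma}.$$
The quotient $\frac{1-t^\gamma}{1-t}$ is the slope of a chord of the concave function $t^\gamma$ between $t$ and $1$. It is therefore non-increasing in $t$, and at least $\gamma$. Since $t$ decreases as $z$ increases, $\Phi'$ is non-increasing and takes values in $(0,1]$. Put $\beta=\Phi'(0)$. By concavity, $\Phi(z)\le\Phi(0)+\beta z$. As $e^{\Phi(0)}=2^\gamma-1=\frac1{q-1}$, setting $z=\ln y$ and exponentiating gives~\eqref{eq:calculus}.
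\end{proof}

\section{Existence of Pseudorandom Seeds}\label{app:random}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
Choose all values $h_s(j)$ independently, equal to $k\in[K]$ with probability $x_k$ and to $0$ otherwise. Write $\bar f=\frac1m\sum_jf(j)$. A \emph{test} is a triple $(\sigma,t,k)$ with $|\dom\sigma|<C$, $t\notin\dom\sigma$, and $k\in[K]$. Its function is
$$\phi(j)=\frac{\one[j\in Z_\sigma]}{x_\sigma}\left(\frac{\one[h_t(j)=k]}{x_k}-1\right).$$
We have $|\phi|\le1/\delta$ and $\overline{f\phi}=\avg f_{\sigma+(t,k)}-\avg f_\sigma$. There are at most $P=(2K|\Sigma|)^C$ tests and at most $P$ patterns.

Call an ordered pair of tests $(\sigma,t,k),(\sigma',t',k')$ \emph{separated} if $t\notin\dom\sigma'\cup\{t'\}$. For such a pair, the second factor of $\phi(j)$ has mean zero and is independent of all other factors of $\phi(j)\phi'(j)$. So the products $\phi(j)\phi'(j)$ have mean zero. They are independent over $j$ and bounded in absolute value by $\delta^{-2}$. Hoeffding's inequality gives
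$$\prob\big[|\overline{\phi\phi'}|>\delta^4/2\big]\le2\exp(-m\delta^{12}/8).$$
Likewise, $\avg1_\sigma$ is an average of $m$ independent variables in $[0,1/\delta]$ with mean $1$. So $|\avg1_\sigma-1|>\delta^2$ has probability at most $2\exp(-2m\delta^6)$. For $m\ge m_0=32\delta^{-12}\ln P$, these bad events have total probability at most $4P^2\cdot P^{-4}<1$. Fix an outcome that avoids them all. Then (i) holds.

For (ii), suppose that $D\ge1$ seeds influence $f$. For each such seed $t$, choose a test $(\sigma_t,t,k_t)$ with function $\phi_t$, and a sign $\varepsilon_t$, such that $\varepsilon_t\overline{f\phi_t}>\delta^2$. Let $\Psi=\sum_t\varepsilon_t\phi_t$. For each $t'$, at most $C$ seeds $t$ lie in $\dom\sigma_{t'}\cup\{t'\}$. So at most $CD$ of the $D^2$ ordered pairs of chosen tests are not separated. By Cauchy--Schwarz and $0\le f\le1$,
$$D^2\delta^4<\big(\overline{f\Psi}\big)^2\le\overline{\Psi^2}\le CD\delta^{-2}+D^2\delta^4/2.$$
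Rearranging gives $D<2C\delta^{-6}$.
\end{proof}

\end{document}
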